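\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\STS}{\mathrm{STS}}
\newcommand{\per}{\operatorname{per}}

\begin{document}
\title{Counting Steiner Triple Systems with near Linear Error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the number of Steiner triple systems on $n$ points is $(n/e^2)^{n^2/6}\exp(O(n\log^7n))$ for $n\equiv1,3\pmod 6$. The earlier estimate, due to Keevash and to Linial and Luria, has an error of the form $\exp(O(n^{2-a}))$ for a small constant $a>0$. Up to the power of the logarithm, our precision is what the classical permanent inequalities give for Latin squares. The lower bound comes from a sampling algorithm that uses random splitting to reduce the construction of a triple system to a sequence of bipartite matching problems.

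As an application, we show that almost every Steiner triple system contains at most $(1+o(1))n^2/24$ Pasch configurations.
\end{abstract}

\section{Introduction}

A Steiner triple system on $n$ points is a family of triples such that every pair of points lies in exactly one of them. Equivalently, it is a partition of the edges of $K_n$ into triangles. Kirkman \cite{Kirkman} proved in 1847 that one exists precisely when $n\equiv1,3\pmod6$. Let $\STS(n)$ denote the number of such systems on a labeled set of $n$ points. Wilson \cite{Wilson} conjectured in 1974 that
\[\STS(n)=\left((1+o(1))\frac{n}{e^2}\right)^{n^2/6}.\]
Linial and Luria \cite{LL} proved the upper bound by an entropy argument, and Keevash \cite{Keevash} proved the lower bound using his work on the existence of designs. In quantitative form (see Kwan \cite{Kwan}), these results determine $\ln\STS(n)$ up to an additive $O(n^{2-a})$, for a small constant $a>0$. To our knowledge, no estimate with error below $n^{3/2}$ was known.

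Much more is known for Latin squares, which are the tripartite analogue. A Latin square is a sequence of perfect matchings in regular bipartite graphs. The permanent inequalities of Br\`egman \cite{Bregman} and of Egorychev and Falikman \cite{Egorychev,Falikman} therefore determine the logarithm of their number up to $O(n\log^2n)$; see \cite[Chapter 17]{vLW}. This precision is a basic tool in the study of random Latin squares, for example in the work of Kwan, Sah and Sawhney \cite{KSS} on intercalates, and of Lesgourgues and Postle \cite{LP} on subsquares. Triple systems have no such description, and it has been an open problem to count them with comparable accuracy.

The existing methods meet a barrier at $n^{3/2}$ on both sides. The argument of Linial and Luria loses a term of this order. The lower bounds delete random triangles from $K_n$ for as long as they can, and finish by absorption \cite{Keevash,GKLO}. However, Bohman, Frieze and Lubetzky \cite{BFL} showed that random triangle removal gets stuck with $n^{3/2+o(1)}$ edges remaining. In this paper we pass the barrier and bring the error down to near linear.

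\begin{theorem}\label{thm_main}
For $n\equiv1,3\pmod6$,
\[-O(n\log^7n)\;\leq\;\ln\STS(n)-\frac{n^2}{6}(\ln n-2)\;\leq\;O(n\log^2n).\]
\end{theorem}

An estimate of this strength reaches upper tail events, which are too likely for the earlier estimates to detect. A \textit{Pasch configuration} consists of four triples on six points, with each point in two triples and any two triples sharing one point. It is the analogue of an intercalate. There are $(1+o(1))n^6/24$ possible copies, which suggests that a random system contains about $n^2/24$.

\begin{theorem}\label{thm_pasch}
Fix $\varepsilon>0$. A uniformly random Steiner triple system on $n$ points has more than $(1+\varepsilon)n^2/24$ Pasch configurations with probability at most $\exp(-\Omega(n\log^8n))$.
\end{theorem}

Our use of a spread-out sampler is suggested by the algorithm of Chiplunkar and Vishwanathan \cite{CV} for the TSP in regular graphs. They sample an edge coloring by splitting each vertex in two, distributing its edges between the copies at random, solving the split problem, and fusing the copies again. The resulting distribution need not be close to uniform. Their idea is that it can be controlled anyway, by counting the splits compatible with any fixed output. This shows that the distribution is very spread out, and a count of the bad outputs then shows that they are unlikely. (The bound they obtain matches Schrijver's lower bound \cite{Schrijver} on the number of edge colorings. For a related use of entropy on cycle covers, see \cite{CDGHMM}.)

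Our sampler for triple systems also makes random splits, and we measure its spread by entropy. Divide the points into halves $A$ and $B$. A point $b\in B$ has two roles in the triples that meet both halves. It is a \textit{color} given to pairs inside $A$, and it is a \textit{vertex} of pairs inside $B$ that get colors from $A$. We split every point into these two roles, and distribute the pairs of $A\times B$ between the roles at random. What remains is two separate edge coloring problems. In each of them, a second random split turns every color class into a bipartite perfect matching. Perfect matchings continue to exist in graphs of polylogarithmic degree, long after the triangles have disappeared, and this is why the barrier goes away. Triangle removal is used only while the graph is dense.

Several other ingredients come from earlier work. Assigning the 1-factors of a graph to the points of a subsystem is a classical construction \cite{Kirkman,DW}. Reductions from triple systems to edge coloring appear in the work of Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} on thresholds. Ferber, Jain and Sudakov \cite{FJS} count 1-factorizations by passing to bipartite subgraphs. Our use of fractional matchings follows \cite{LSW,CK}.

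The algorithm is described in Section \ref{sec_alg} and analyzed in Section \ref{sec_analysis}. Section \ref{sec_upper} contains the upper bound and the proof of Theorem \ref{thm_pasch}.

\section{The Randomized Algorithm}\label{sec_alg}

Throughout, $n\equiv1,3\pmod 6$ is large and $L=\ln n$. An event holds \textit{with overwhelming probability} (w.o.p.) if it fails with probability $\exp(-\Omega(L^2))$. The intersection of polynomially many such events also holds w.o.p. We write $\Ent$ for Shannon entropy in natural units, $J$ for the all-ones matrix, and $\|\cdot\|$ for the spectral norm. We identify a graph with its adjacency matrix. Implicit constants in the conclusion of a lemma may depend on those in its hypothesis.

Let $k$ be the least integer with $k\geq L^6$ and $k\equiv n\pmod{12}$, and put
\[m=\frac{n-k}{2},\qquad t=\frac{m(m-2k-2)}{12}.\]
Then $m$ is divisible by $6$, $t$ is an integer, and $k\equiv1,3\pmod6$.

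Besides Hoeffding's inequality, for independent sums and for sampling without replacement, we use the following published results.

\begin{enumerate}
\item[(F1)] (Egorychev \cite{Egorychev}, Falikman \cite{Falikman}.) A doubly stochastic $h\times h$ matrix has permanent at least $h!/h^h\geq e^{-h}$.
\item[(F2)] (A special case of Canfield, Greenhill and McKay \cite{CGM}.) Suppose that the integers $\alpha_1,\ldots,\alpha_m$ and $\beta_1,\ldots,\beta_m$ are all $m/2+O(L\sqrt m)$, and $\sum\alpha_i=\sum\beta_j=m^2/2$. The number of 0-1 matrices with these row and column sums is
\[\binom{m^2}{m^2/2}^{-1}\prod_i\binom{m}{\alpha_i}\prod_j\binom{m}{\beta_j}\cdot e^{O(L^4)}=2^{m^2}e^{-O(mL^2)}.\]
\item[(F3)] (Ferber and Jain \cite{FJ}.) If $k$ is large enough, then every $k$-regular graph on an even number of vertices, whose nontrivial eigenvalues are less than $k^{0.9}$ in absolute value, can be partitioned into $k$ perfect matchings.
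\item[(F4)] (Tropp \cite{Tropp}.) Consider a martingale of symmetric $q\times q$ matrices starting at $0$. Suppose that its increments have norm at most $a$, and that the sum of their conditional second moments has norm at most $v$. Then its norm ever reaches $y$ with probability at most $2q\exp\left(-\frac{y^2/2}{v+ay/3}\right)$. The case $q=1$ is Freedman's inequality.
\item[(F5)] (Kahn and Lov\'asz; see \cite{AF}.) A graph without isolated vertices has at most $\prod_v(\deg(v)!)^{1/(2\deg(v))}$ perfect matchings.
\end{enumerate}

The algorithm chooses its matchings by the following rule.

\begin{definition}
Let $F$ be a bipartite graph of average degree $d$ that has a perfect matching. Let $x$ be a fractional perfect matching of $F$ minimizing $\max_e|dx_e-1|$, with ties broken by a fixed rule. A \textit{balanced matching} of $F$ is a sample from the distribution of largest entropy on the perfect matchings of $F$ in which every edge $e$ has probability $x_e$.
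\end{definition}

Distributions with these marginals exist by Birkhoff's theorem. The procedure {\sc Fill} receives a graph and a 0-1 matrix whose rows are indexed by the vertices. Each column is a color, and its support is the set of vertices that the color must cover. A procedure \textit{fails}, and stops, if it is asked to choose an object that does not exist.

\begin{algorithm}[ht]
\caption{{\sc Fill}$(G,\Lambda)$}
\begin{algorithmic}[1]
\FOR{each column $b$ of $\Lambda$, in a uniformly random order}
\STATE Let $N$ be the support of the column. Split $N$ uniformly at random into an ordered pair $(X,Y)$ of sets of equal size.
\STATE Let $M_b$ be a balanced matching of the bipartite graph $G[X,Y]$. Delete $M_b$ from $G$.
\ENDFOR
\STATE Partition the remaining graph into perfect matchings by a fixed rule.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{{\sc RandTripleSystem}$(n)$}
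\begin{algorithmic}[1]
\STATE Fix a partition of the points into $A,B,C$, of sizes $m,m,k$. Fix a Steiner triple system on $C$ and output its triples.
\STATE Starting from the complete graph on $A$, repeat $t$ times: output a uniformly random triangle and delete its edges. Call the resulting graph $G_A$. Obtain $G_B$ independently in the same way.
\STATE Choose a uniformly random 0-1 matrix $\Lambda$, indexed by $A\times B$, in which row $a$ has sum $\deg_{G_A}(a)-k$ and column $b$ has sum $m-(\deg_{G_B}(b)-k)$.
\STATE Run {\sc Fill}$(G_A,\Lambda)$ and {\sc Fill}$(G_B,(J-\Lambda)^{T})$ independently. For every $z\in A\cup B$ and $uv\in M_z$, output $\{u,v,z\}$.
\STATE Each call ends with $k$ perfect matchings. In each call, assign these to the points of $C$, and output $\{u,v,c\}$ for every edge $uv$ of the matching assigned to $c$.
\end{algorithmic}
\end{algorithm}

Let us check that these steps fit together. The graphs $G_A$ and $G_B$ have average degree $m-1-6t/m=m/2+k$. Hence the row sums and the column sums of $\Lambda$ both total $m^2/2$. All degrees in $G_A$ and $G_B$ are odd, as is $k$, so every line sum of $\Lambda$ and of $J-\Lambda$ is even.

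In each call to {\sc Fill}, a vertex $v$ lies in the support of exactly $\deg(v)-k$ columns, so the graph left at the end is $k$-regular. A pair $ab\in A\times B$ is covered through $M_b$ if $\Lambda_{ab}=1$, and through $M_a$ otherwise. The other pairs are also covered exactly once. Thus a successful run outputs a Steiner triple system. We regard the output of any other run as a single failure symbol.

\begin{theorem}\label{thm_sampler}
{\sc RandTripleSystem} succeeds w.o.p., and its output has entropy at least $\frac{n^2}{6}(L-2)-O(nL^7)$.
\end{theorem}

The output takes at most $\STS(n)+1$ values, so the lower bound in Theorem \ref{thm_main} follows from Theorem \ref{thm_sampler}.

\section{Analysis of {\sc RandTripleSystem}}\label{sec_analysis}

We begin with Step 2. The next lemma is a simple case of the analysis of triangle removal in \cite{BFL}. We include a proof because we also need a spectral bound.

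\begin{lemma}\label{lem_removal}
W.o.p., Step 2 succeeds in $A$, all degrees of $G_A$ are $m/2+O(L\sqrt m)$, and
\[\left\|\frac{G_A}{m/2+k}-\frac Jm\right\|=O\left(\frac{L}{\sqrt m}\right).\]
The ordered list $T_A$ of deleted triangles satisfies
\[\Ent(T_A)-\ln t!\geq\frac{m^2}{12}(\ln m+4\ln2-2)-O(nL^7).\]
\end{lemma}

\begin{proof}
After $i\leq t$ deletions, the graph $G_i$ has $e_i=\binom m2-3i$ edges and density $p_i=e_i/\binom m2\geq1/2$. Note that $p_{i+1}/p_i=1-3/e_i$. Let $Q_i$ be the number of triangles, and $y_{uv}$ the number of common neighbors of distinct vertices $u,v$. Put $\varepsilon_i=e^{Di/m^2}L/\sqrt m$, where $D$ is a large constant. We freeze all quantities at the first time that some $y_{uv}$ leaves the interval $(1\pm\varepsilon_i)p_i^2m$. Before that time, since $3Q_i=\sum_{e\in G_i}y_e$, an edge $e$ is deleted in the next step with probability
\begin{equation}\label{eq_rate}
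\frac{y_e}{Q_i}=\frac{3}{e_i}(1+O(\varepsilon_i)),
\end{equation}
with an implicit constant independent of $D$.

A vertex $w$ stops being a common neighbor of $u$ and $v$ when $uw$ or $vw$ is deleted. Both are deleted with probability at most $1/Q_i=O(m^{-3})$. So the expected change of $y_{uv}$ is $-(6y_{uv}/e_i)(1+O(\varepsilon_i))$, and that of $y_{uv}/(p_i^2m)$ is $O(\varepsilon_i/m^2)$. These expected changes sum to $O(\varepsilon_i/D)$ up to time $i$.

The number $y_{uv}$ changes by at most $2$ in a step, and it changes with probability $O(1/m)$. Thus the martingale part of $y_{uv}/(p_i^2m)$ has increments $O(1/m)$ and conditional variances $O(m^{-3})$. By (F4), it stays below $L/(2\sqrt m)$ in absolute value w.o.p. The initial value of $y_{uv}/(p_i^2m)$ is $1-2/m$. Hence, for large $D$, w.o.p.\ we never freeze.

If $T$ is the next triangle deleted, then
\[\frac{G_{i+1}}{p_{i+1}}-\frac{G_i}{p_i}=\frac{1}{p_{i+1}}\left(\frac{3G_i}{e_i}-T\right).\]
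By (\ref{eq_rate}), the conditional mean of this matrix has entries $O(\varepsilon_i/m^2)$, and so has norm and row sums $O(\varepsilon_i/m)$. The matrix itself has norm and row sums $O(1)$. Each vertex lies in $T$ with probability $O(1/m)$, so the conditional second moments of the matrix, and of each row sum, are $O(1/m)$ in norm. By (F4), w.o.p.\ the matrix $G_t/p_t-(J-I)$ has norm and row sums $O(L\sqrt m)$. As $p_t(m-1)=m/2+k$, the first assertion follows.

The expected number of triangles destroyed in a step is $\sum_{e\in G_i}y_e^2/Q_i-2$. All the $y_e$ are within a factor $1+O(\varepsilon_i)$ of their mean $3Q_i/e_i$, so this is at most $(9Q_i/e_i)(1+O(\varepsilon_i^2))$. The relative change in $Q_i$ is always $O(m^{-2})$, and $\ln p_i^3$ decreases by at least $9/e_i$. Consequently the expected change of $\ln(Q_i/p_i^3)$ is at least $-O(L^2/m^3)$. Summing this over the steps, and using that freezing is overwhelmingly unlikely, the chain rule gives
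\[\Ent(T_A)\geq\sum_{i<t}\left(\ln\frac{m^3p_i^3}{6}-O\left(\frac{L^2}{m}\right)\right)=\frac{m^2}{6}\int_{1/2}^1\ln\frac{m^3p^3}{6}\,dp-O(mkL).\]
The main term is $\frac{m^2}{12}\left(\ln\frac{m^3}{6}+3\ln2-3\right)$. Subtracting $\ln t!=\frac{m^2}{12}\left(\ln\frac{m^2}{12}-1\right)+O(mkL)$ completes the proof.
\end{proof}

We next show that balanced matchings behave well in nearly regular expanders.

\begin{lemma}\label{lem_matching}
Let $\eta\leq L^{-5/4}$. Let $F$ be a bipartite graph with parts $X,Y$ of size $h\leq n$ and average degree $d>0$. Suppose that all degrees are $(1+O(\eta))d$, and that the second singular value of the biadjacency matrix is $o(d)$. Then $F$ has a perfect matching, and a balanced matching $M$ satisfies
\[\Pr[e\in M]=\frac{1+O(\eta L)}{d}\quad\text{for all }e\in F,\qquad\Ent(M)\geq h\left(\ln d-1-O(\eta^2L^2)\right).\]
\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the random walk on $F$. Apart from the simple eigenvalues $\pm1$, its eigenvalues are $o(1)$. Define $g_v=d/\deg(v)-1$ on $X$ and $g_v=1-d/\deg(v)$ on $Y$. Then $\|g\|_\infty=O(\eta)$ and $\sum_v\deg(v)g_v=0$. With $P'=(I+P)/2$, it follows that
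\[\|(P')^jg\|_\infty\leq\min\left\{1,\;O(\sqrt n)(2/3)^j\right\}\|g\|_\infty.\]
So $\psi=\frac12\sum_{j\geq0}(P')^jg$ satisfies $(I-P)\psi=g$ and $\|\psi\|_\infty=O(\eta L)=o(1)$. Give the edge $uv$, with $u\in X$ and $v\in Y$, the positive weight $(1+\psi_u-\psi_v)/d$. The total weight is $\deg(u)(1+g_u)/d=1$ at $u$, and $\deg(v)(1-g_v)/d=1$ at $v$. This is a fractional perfect matching. Hence $F$ has a perfect matching, and the vector $x$ that defines $M$ also has $dx_e=1+O(\eta L)$.

For positive edge weights $W$, we claim that
\[\per W\geq e^{-h}\prod_e(W_e/x_e)^{x_e}.\]
Scaling a row or a column of $W$ multiplies both sides by the same factor. Since $x>0$, every edge lies in a perfect matching, so $W$ can be scaled to be doubly stochastic \cite{SK}. The product is then at most $1$ by Jensen's inequality, and the claim follows from (F1). By convex duality for the maximum entropy problem,
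\[\Ent(M)=\inf_W\Big(\ln\per W-\sum_ex_e\ln W_e\Big)\geq\sum_ex_e\ln\frac1{x_e}-h.\]
Finally, $\sum_e(dx_e-1)=0$, and therefore
\[\sum_ex_e\ln(dx_e)\leq\sum_ex_e(dx_e-1)=\frac1d\sum_e(dx_e-1)^2=O(h\eta^2L^2).\qedhere\]
\end{proof}

The columns of $\Lambda$ are not independent, and the last few are nearly determined by the earlier ones. The following lemma shows that a column still looks random as long as $R_0=\lceil L^{9/2}\rceil$ columns remain.

\begin{lemma}\label{lem_column}
Let $R_0\leq R\leq m$ and $\eta=L/\sqrt R$. Let $\Lambda$ be uniformly random among the $m\times R$ 0-1 matrices with given row sums $(\frac12+O(\eta))R$ and given column sums $(\frac12+O(\eta))m$. Let $N$ be the support of a fixed column, and put $\sigma=|N|/m$ and $\xi_v=\mathbf 1[v\in N]-\sigma$.
\begin{enumerate}
\item[(a)] For each fixed set $S$ of rows, w.o.p.\ $|N\cap S|=|S|/2+O(\eta|S|+L\sqrt{|S|})$.
\item[(b)] For distinct rows $u,v$, we have $\E\xi_u=O(\eta)$ and $\E\xi_u\xi_v=O(\eta^2)$.
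\end{enumerate}
\end{lemma}

\begin{proof}
We first show by a switching that two given rows $u,u'$ differ in at least $R/200$ columns, except with probability $e^{-\Omega(R)}$. Let $\mathcal M_j$ be the set of matrices in which they differ in exactly $j$ columns. Consider a member of $\mathcal M_j$ with $j\leq R/100$. Let $B_1$ be the set of columns where both rows are $1$, and $B_0$ the set where both are $0$. Then $0.48R\leq|B_1|\leq(\frac12+o(1))R$.

Suppose that row $w$ has $z_w$ zeros in $B_1$. By its row sum, it has at least $z_w-0.02R$ ones in $B_0$. By the column sums, the average of $z_w$ is at least $0.23R$. So the number of triples $(w,b,b')$ with $b\in B_1$, $b'\in B_0$, $\Lambda_{wb}=0$ and $\Lambda_{wb'}=1$ is at least
\[\sum_wz_w(z_w-0.02R)\geq0.04mR^2,\]
by convexity. Flipping the four entries in rows $u,w$ and columns $b,b'$ gives a member of $\mathcal M_{j+2}$. Each member of $\mathcal M_{j+2}$ arises in at most $m(j+2)^2\leq0.0002mR^2$ ways. Thus $|\mathcal M_j|\leq|\mathcal M_{j+2}|/200$ for all $j\leq R/100$, which proves the claim.

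Now fix disjoint pairs of rows $(u_1,u_1'),\ldots,(u_q,u_q')$. Condition on all other rows, and on the sum of the two rows in each pair. In each pair, the columns where the rows differ are then divided between the two rows uniformly at random, in prescribed numbers, and independently of the other pairs. So the variables $\xi_{u_i}-\xi_{u_i'}\in\{-1,0,1\}$ are conditionally independent. The conditional mean of each is either zero, or the difference of the two row sums divided by the number of columns where the rows differ. By the claim, all these means are $O(\eta)$, except with probability $me^{-\Omega(R)}$.

For (a), let $S'$ be an independent uniformly random set of $|S|$ rows. Pair $S\setminus S'$ with $S'\setminus S$. Hoeffding's inequality gives $|N\cap S|-|N\cap S'|=O(\eta|S|+L\sqrt{|S|})$ w.o.p. It also gives $|N\cap S'|=\sigma|S|+O(L\sqrt{|S|})$ w.o.p., and $\sigma=\frac12+O(\eta)$.

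For (b), taking $q=1$ and $q=2$ shows that
\[\E(\xi_u-\xi_{u'})=O(\eta),\qquad\E(\xi_u-\xi_{u'})(\xi_v-\xi_{v'})=O(\eta^2)\]
whenever the rows involved are distinct. Average over all $u'$ and $v'$, and use $\sum_w\xi_w=0$. The terms with a repeated row contribute $O(1/m)$, which is $O(\eta^2)$.
\end{proof}

We can now analyze {\sc Fill}. Two features of the proof are worth pointing out. The errors do not compound, because the degrees in each bipartite graph are controlled by a fresh column. Also, although these degrees fluctuate by a relative amount $\eta$, the loss in entropy is of second order in $\eta$.

\begin{lemma}\label{lem_fill}
Let $G$ be a graph on $m$ vertices with average degree $m/2+k$, satisfying the degree and spectral bounds of Lemma \ref{lem_removal}. Let $\Lambda$ be a uniformly random $m\times m$ 0-1 matrix with row sums $\deg(v)-k$ and with given even column sums, all of which are $m/2+O(L\sqrt m)$. Then {\sc Fill}$(G,\Lambda)$ succeeds w.o.p., and
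\[\Ent\big((M_b)_b\mid\Lambda\big)\geq\frac{m^2}{4}(\ln m-2\ln2-2)-O(nL^6).\]
\end{lemma}

\begin{proof}
Reveal the order of the columns at the start, and reveal each column only when it is processed. Given the history, the unprocessed columns form a uniformly random matrix with their line sums. Let $\sigma_bm$ be the sum of column $b$.

When $R$ columns remain, write $G$ for the current graph, $r$ for its average degree, and $\eta=L/\sqrt R$. The degree of $v$ is $k$ plus its remaining row sum. Also, $r$ is $k$ plus the sum of $\sigma_b$ over the remaining columns. So $r$ is determined by the order, and $r=\Theta(k+R)$. For $R\geq R_0$, call the current state \textit{good} if there has been no failure and
\begin{enumerate}
\item[(i)] every remaining row sum is within $c\eta R$ of $R/2$;
\item[(ii)] $\|G/r-J/m\|\leq L^{-1/2}$.
\end{enumerate}
Here $c$ is a large constant. Given $\Lambda$, the last $R$ columns are a uniformly random set of columns. Hence the bound in (i) holds w.o.p.\ for all $R\geq R_0$. In a good state all degrees are $(1+O(\eta))r$, and Lemma \ref{lem_column} applies to the remaining columns.

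\medskip\noindent\textbf{One step.} Condition on a history ending in a good state with $R>R_0$. Let $N$ be the support of the next column, $s=|N|$ and $\sigma=s/m$. Let $F=G[X,Y]$, let $d$ be its average degree, and let $M$ be the matching chosen.

Apply Lemma \ref{lem_column}(a) to each neighborhood, and then Hoeffding's inequality to the split. Since $L/\sqrt r=O(\eta)$, w.o.p.
\begin{equation}\label{eq_split}
\text{every vertex has }(1+O(\eta))r/4\text{ neighbors in each of }X\text{ and }Y.
\end{equation}
By (ii), the biadjacency matrix of $F$ is within norm $o(r)$ of a matrix of rank one. So Lemma \ref{lem_matching} applies whenever (\ref{eq_split}) holds. In particular, the step succeeds w.o.p. If it fails, we set $M=\emptyset$ in the calculation below.

An edge inside $N$ crosses the split with probability $s/(2(s-1))$. By Lemma \ref{lem_column}(b), an edge $e$ of $G$ therefore lies in $F$ with probability $(1+O(\eta))/8$. Lemma \ref{lem_matching} now gives
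\begin{equation}\label{eq_marginal}
\Pr[e\in M]=\frac{1+O(\eta L)}{2r}=(1+O(\eta L))\frac{\sigma}{r}.
\end{equation}

\medskip\noindent\textbf{The state stays good.} The change in $G/r$ during the step is
\[\frac{G-M}{r-\sigma}-\frac Gr=\frac{1}{r-\sigma}\left(\frac{\sigma}{r}G-M\right).\]
This matrix has norm $O(1/r)$. By (\ref{eq_marginal}), its conditional mean has entries $O(\eta L/r^2)$ on the edges of $G$ and zeros elsewhere, and hence has norm $O(\eta L/r)$. Stop at the first state that is not good, or when $R=R_0$. The norms of the conditional means sum to at most
\[O\Big(\sum_{R\geq1}\frac{L^2}{\sqrt R\,(k+R)}\Big)=O\Big(\frac{L^2}{\sqrt k}\Big)=O\Big(\frac1L\Big).\]
For the martingale part, (F4) applies with $a,v=O(1/k)$ and bounds the norm by $L/\sqrt k$ w.o.p. Together with the initial spectral bound, this shows that w.o.p.
\begin{equation}\label{eq_spec}
\|G/r-J/m\|=O(1/L)
\end{equation}
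up to and including the stopping time. This is stronger than (ii). So w.o.p.\ all states with $R\geq R_0$ are good and satisfy (\ref{eq_spec}).

\medskip\noindent\textbf{The last columns.} When $R=R_0$, reveal all the remaining columns and choose their splits in advance. By the argument above, w.o.p.\ each of them satisfies (\ref{eq_split}) in the current graph, with $\eta=L^{-5/4}$. From now on at most $R_0$ matchings are deleted. This changes the degrees, and the adjacency matrix in norm, by at most $R_0=O(L^{-3/2}r)$. Hence Lemma \ref{lem_matching} applies at every remaining step.

The final graph is $k$-regular. By (\ref{eq_spec}), its nontrivial eigenvalues are $O(k/L)=O(k^{5/6})$. Since $m$ is even, (F3) partitions it into perfect matchings. Thus {\sc Fill} succeeds w.o.p.

\medskip\noindent\textbf{Entropy.} Conditioning on the order of the columns cannot increase entropy. Given the order, $\Lambda$ and the earlier matchings, the distribution of $M$ depends only on $G$ and $N$. By the chain rule, it suffices to add up lower bounds for $\Ent(M\mid N)$, computed given a history that ends in a good state with $R>R_0$.

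Here we count compatible splits; a similar count appears in \cite{CV}. There are $\binom{s}{s/2}$ equally likely splits of $N$, and a fixed perfect matching of $N$ crosses exactly $2^{s/2}$ of them. Since failure is overwhelmingly unlikely,
\begin{align}
\Ent(M\mid N)&=\Ent(X\mid N)-\Ent(X\mid N,M)+\Ent(M\mid N,X)\notag\\
&\geq\frac s2\ln2-O(L)+\Ent(M\mid N,X).\label{eq_count}
\end{align}

To bound the last term we need the mean of $d$. Using $\sum_v\xi_v=0$ and Lemma \ref{lem_column}(b),
\[\E\,e(G[N])=\sigma^2e(G)+\sigma\sum_v(\deg(v)-r)\,\E\xi_v+\sum_{uv\in G}\E\xi_u\xi_v=(1+O(\eta^2))\frac{\sigma^2rm}{2}.\]
In expectation, at least half of these edges cross the split. As $d=e(F)/(s/2)$, we get $\E d\geq(1-O(\eta^2))\sigma r/2$. On the event (\ref{eq_split}) we also have $d=(1+O(\eta))\sigma r/2$. Applying $\ln(1+z)\geq z-z^2$ for small $z$, the mean of $\ln d$ given this event is at least $\ln(\sigma r/2)-O(\eta^2)$. Lemma \ref{lem_matching} and (\ref{eq_count}) now give
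\[\Ent(M\mid N)\geq\frac{\sigma m}{2}\big(\ln(\sigma r)-1\big)-O\left(\frac{mL^4}{R}\right).\]

Let $r_b$ be the value of $r$ just before column $b$ is processed. The error terms sum to $O(mL^5)$. Including the main terms for the last $R_0$ columns costs $O(mR_0L)$, and the states that are not good cost $o(1)$. So the entropy is at least the expectation, over the order, of
\[\frac m2\sum_b\sigma_b(\ln\sigma_b+\ln r_b-1)-O(nL^6).\]
We have $\sum_b\sigma_b=m/2$, and so $\sum_b\sigma_b\ln\sigma_b\geq-\frac m2\ln2$ by convexity. Column $b$ lowers $r$ from $r_b$ to $r_b-\sigma_b$, so for every order
\[\sum_b\sigma_b\ln r_b\geq\int_k^{k+m/2}\ln z\,dz\geq\frac m2\left(\ln\frac m2-1\right).\]
Substituting these bounds proves the lemma.
\end{proof}

It remains to add up the contributions.

\begin{proof}[\textbf{Proof of Theorem \ref{thm_sampler}}]
W.o.p., both $G_A$ and $G_B$ satisfy the bounds of Lemma \ref{lem_removal}. Condition on lists $T_A,T_B$ for which they do. By (F2), Step 3 succeeds and $\Lambda$ has entropy $m^2\ln2-O(mL^2)$. Each of $\Lambda$ and $(J-\Lambda)^T$ is uniformly random among the matrices with its line sums. So Lemma \ref{lem_fill} applies to both calls, and the algorithm succeeds w.o.p.

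Let $Z$ record $T_A$, $T_B$, $\Lambda$ and the matchings $M_z$ for $z\in A\cup B$, with a failure symbol in place of anything that was not produced. The two calls to {\sc Fill} are independent given $T_A,T_B,\Lambda$. By the chain rule and Lemmas \ref{lem_removal} and \ref{lem_fill},
\begin{align*}
\Ent(Z)-2\ln t!&\geq\frac{m^2}{6}(\ln m+4\ln2-2)+m^2\ln2+\frac{m^2}{2}(\ln m-2\ln2-2)-O(nL^7)\\
&=\frac{2m^2}{3}(\ln(2m)-2)-O(nL^7)\\
&=\frac{n^2}{6}(L-2)-O(nL^7),
\end{align*}
where the last step uses $2m=n-O(L^6)$.

The output is a function of $Z$. A successful output determines $Z$ up to the orders of the two lists, that is, up to $t!^2$ possibilities. Altogether $Z$ takes $e^{O(n^2L)}$ values, and failure is overwhelmingly unlikely. So the entropy of $Z$ given the output is at most $2\ln t!+o(1)$, and the theorem follows.
\end{proof}

\section{An Upper Bound and Pasch Configurations}\label{sec_upper}

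For the upper bound we expose the points in a random order, following Linial and Luria \cite{LL}. They then expose the triples through a point one at a time. We instead treat these triples together, as a perfect matching, and apply (F5). For use in Theorem \ref{thm_pasch}, we allow some triples to be prescribed.

A \textit{partial system} is a family $U$ of triples that covers each pair at most once. Let $d_U(v)$ be the number of covered pairs containing $v$.

\begin{lemma}\label{lem_upper}
There is an absolute constant $c_0>0$ such that every partial system $U$ with $u\leq n^{3/2}$ triples is contained in at most
\[\exp\Big(\frac{n^2}{6}(L-2)-uL+\frac{c_0}{n}\sum_vd_U(v)^2+O(nL^2)\Big)\]
Steiner triple systems.
\end{lemma}

\begin{proof}
Let $G$ be the graph of uncovered pairs, and let $y_e$ be the number of its triangles containing the edge $e$. We may assume that $G$ has a triangle decomposition. Let $S$ be a uniformly random one, and write $x\circ v$ for the third point of the triple of $S$ containing $xv$.

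Give the points independent uniform marks in $[0,1]$. Visit them in decreasing order of mark, and at each point $x$ reveal all triples of $S$ through $x$. Just before $x$ is visited, consider the edges of $G$ that lie in no revealed triple. Let $\Gamma_x$ be the graph that these edges induce on the neighbors of $x$ along such edges. The new triples through $x$ correspond to a perfect matching of $\Gamma_x$.

For $1\leq j\leq n$, the bound $j!\leq ej^{j+1/2}e^{-j}$ gives $(j!)^{1/j}\leq(j+L+2)/e$. So the chain rule and (F5) give
\[\Ent(S)\leq\frac12\,\E\sum_x\sum_{v\in\Gamma_x}\big(\ln(\deg_{\Gamma_x}(v)+L+2)-1\big).\]

Fix $S$, an edge $xv$ of $G$, and the mark $\tau$ of $x$. We have $v\in\Gamma_x$ exactly when $v$ and $x\circ v$ have marks below $\tau$, which has probability $\tau^2$. Suppose that this happens. Any neighbor $w\neq x\circ v$ of $v$ in $\Gamma_x$ is a common neighbor of $x$ and $v$ in $G$, and the points $w$, $x\circ w$, $v\circ w$ must all have marks below $\tau$. These three points are distinct from each other and from $x$, $v$, $x\circ v$. So the conditional mean of $\deg_{\Gamma_x}(v)$ is at most $1+y_{xv}\tau^3$.

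Apply Jensen's inequality, substitute $z=\tau^3$, and apply Jensen's inequality again over the edges. For any $y\geq n/2$ that is at least the average of the $y_e$, we obtain
\begin{equation}\label{eq_upper}
\Ent(S)\leq\frac{e(G)}{3}\int_0^1\big(\ln(yz+L+3)-1\big)\,dz\leq\frac{e(G)}{3}(\ln y-2)+O(nL^2).
\end{equation}

Here $e(G)=\binom n2-3u$. Put $\Sigma=\sum_vd_U(v)^2$. By the Bonferroni inequalities, $G$ has at most $\binom n3-3u(n-2)+\Sigma/2$ triangles. Let $y$ be three times this bound, divided by $e(G)$. Then $y\geq n/2$, and
\[\ln y\leq L-\frac{6u}{\binom n2}+O\left(\frac{\Sigma}{n^3}+\frac{u^2}{n^4}\right).\]
Since $u^2/n^2\leq n$, inequality (\ref{eq_upper}) becomes
\[\Ent(S)\leq\left(\frac{n^2}{6}-u\right)(L-2)-2u+O\left(\frac{\Sigma}{n}\right)+O(nL^2),\]
as required.
\end{proof}

The case $U=\emptyset$ is the upper bound in Theorem \ref{thm_main}, whose proof is now complete. We finish by comparing Lemma \ref{lem_upper} with the lower bound, using the high moment method of Janson, Oleszkiewicz and Ruci\'nski \cite{JOR}.

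\begin{proof}[\textbf{Proof of Theorem \ref{thm_pasch}}]
For a partial system $U$, put
\[\omega(U)=n^{-|U|}\exp\Big(\frac{c_0}{n}\sum_vd_U(v)^2\Big).\]
For any other family of triples, put $\omega(U)=0$. By Theorem \ref{thm_main} and Lemma \ref{lem_upper}, a uniformly random system contains a given family $U$ of at most $n^{3/2}$ triples with probability at most $e^{O(nL^7)}\omega(U)$.

Let $j=\lceil nL^8\rceil$. We claim that every partial system $U$ with $|U|\leq4j$ satisfies
\begin{equation}\label{eq_extend}
\sum_P\frac{\omega(U\cup P)}{\omega(U)}\leq(1+o(1))\frac{n^2}{24},
\end{equation}
where $P$ ranges over all Pasch configurations on the $n$ points.

Call a point $v$ \textit{heavy} if $d_U(v)\geq n^{2/3}$, and \textit{light} otherwise. There are $O(n^{1/3}L^8)$ heavy points. Adding a new triple multiplies $\omega$ by $O(1/n)$, and by at most $(1+o(1))/n$ if its points are light. We divide the sum according to the number of triples that $P$ shares with $U$.
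\begin{itemize}
\item \textit{None.} The copies on light points contribute at most $(1+o(1))n^2/24$. The others contribute $O(n^{1/3}L^8\cdot n^5\cdot n^{-4})=o(n^2)$.
\item \textit{One, two or three.} There are $O(|U|n)$ pairs of intersecting triples in $U$. Each pair extends to $O(n)$ copies of $P$, and only $O(1)$ of these have a third triple in $U$. So the numbers of copies in the three cases are $O(|U|n^3)$, $O(|U|n^2)$ and $O(|U|n)$. Each case contributes $O(|U|)=o(n^2)$.
\item \textit{Four.} A copy inside $U$ is determined, up to $O(1)$ choices, by its two triples through any one of its points. So $O(|U|n^{2/3})$ copies contain a light point. These two triples are in turn determined by three points, so $O(nL^{24})$ copies consist of heavy points. Both numbers are $o(n^2)$.
\end{itemize}
This proves (\ref{eq_extend}). Let $W$ be the number of Pasch configurations in the random system. Applying (\ref{eq_extend}) $j$ times,
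\[\E W^j\leq e^{O(nL^7)}\sum_{P_1,\ldots,P_j}\omega(P_1\cup\cdots\cup P_j)\leq e^{O(nL^7)}\left((1+o(1))\frac{n^2}{24}\right)^j.\]
By Markov's inequality, $\Pr[W>(1+\varepsilon)n^2/24]\leq\exp(O(nL^7)-\Omega(j))=\exp(-\Omega(nL^8))$.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{thm_main} is not an asymptotic formula for $\STS(n)$, and it leaves open the terms of order $n\log n$ in $\ln\STS(n)$. We have not optimized the exponent $7$. It comes from the subsystem on $C$, which the algorithm plants in every output so that the last step can be completed. Identifying the next term by this method would require a much smaller subsystem, and then the last bipartite graphs would no longer be nearly regular.

It would also be interesting to count Steiner systems with larger blocks to the same precision. The blocks through a point then form a perfect matching in a hypergraph, and we know of no substitute for the permanent bounds that is accurate enough.

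\end{document}
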